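\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\f}{\mathfrak}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ind}{\op{Ind}}
\newcommand{\Wh}{\op{Wh}}
\newcommand{\pr}{\op{pr}}
\newcommand{\re}{\op{Re}}
\newcommand{\im}{\op{Im}}
\newcommand{\rl}{\rho_{\f l}}
\newcommand{\cU}{\mathcal U}
\newcommand{\tU}{\widetilde{\mathcal U}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{The Plancherel Support of a Real Algebraic Homogeneous Space}
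\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{22E46, 43A85, 22E45}
\keywords{Plancherel Measure, Orbit Method, Induced Representation, Momentum Map, Whittaker Model, Unipotent Representation}

\begin{abstract}
Let $G$ be a real reductive algebraic group, $H$ an arbitrary algebraic subgroup, and $\psi$ an additive unitary character of $H$. We prove that every irreducible representation weakly contained in $\Ind_H^G\psi$ is a summand of a representation induced, in the fair range, from a special unipotent representation. Its type is determined by the momentum map. We do not assume that $H$ is reductive, spherical or unimodular, and the statement is exact rather than asymptotic. The proof rests on an unfolding theorem, which reduces all such representations to generalized Whittaker inductions from reductive subgroups.
\end{abstract}

\maketitle

\section{Introduction}

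Let $G$ be an open subgroup of the real points of a connected reductive algebraic group $\mathbf G$ over $\R$. A \emph{datum} for $G$ is a pair $(H,\psi)$. Here $H\subset G$ is open in the real points of an algebraic subgroup $\mathbf H$, and $\psi=e^{i\psi_0}$ for a real algebraic homomorphism $\psi_0\colon\mathbf H\to\mathbb G_a$, which may be zero. We write $X=G/H$ and $L^2(X,\psi)=\Ind_H^G\psi$, with unitary induction. The corresponding twisted cotangent bundle of $X$ has momentum image
\[
\cM(H,\psi)=\op{Ad}^*(G)\cdot\bigl(\Xi(H,\psi)\cap i\f g^*\bigr),\qquad
\Xi(H,\psi)=\{\xi\in\f g_\C^*\mid \xi|_{\f h}=d\psi\}.
\]
The orbit method suggests that $\op{supp}L^2(X,\psi)$, the support of the Plancherel measure, consists of quantizations of coadjoint orbits in $\cM(H,\psi)$.

\bigskip

Suppose for the moment that $\psi=1$ and that $X$ has an invariant density. Harris and Weich \cite{HW} proved an asymptotic form of this prediction for tempered representations with regular infinitesimal character. Harris and Oshima \cite{HO} went beyond the tempered case. The generic element of $\Xi$ is semisimple; let $\f l_X$ be its centralizer. They showed that a representation in the support is the quantization of a semisimple orbit with stabilizer of type $\f l_X$, provided that its parameter is far enough from the root hyperplanes. They asked whether the rest of the support is accounted for in the same way \cite[Question 2]{HO}. This is a question about small parameters, where complementary series might occur, and wave front sets do not detect it. As they note, the answer was known for symmetric spaces and, by work of Benoist and Kobayashi \cite{BK3,BK4}, when $\f l_X$ is a Cartan subalgebra.

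We treat this question for every datum. The literal answer is negative (Section \ref{sec:ex}), because at singular parameters unipotent representations have to be allowed in place of characters. This is the only change that is needed.

\begin{definition}\label{def:arthur}
Let $P=G_1N_1$ be a parabolic subgroup of $G$ with Levi factor stable under a Cartan involution $\theta$. Let $\f q=\f g_{2,\C}+\f u$ be a $\theta$-stable parabolic subalgebra of $\f g_{1,\C}$, with Levi subgroup $G_2\subset G_1$. Let $\f l$ be a Levi subalgebra of $\f g_{2,\C}$, with half sum of positive roots $\rl$. Let $\lambda=\lambda_c+\lambda_n\in i\f g^*$ be central in $\f g_2$, where $\theta\lambda_c=\lambda_c$, $\theta\lambda_n=-\lambda_n$, $\lambda_n$ is central in $\f g_1$, and $(\lambda_c,\alpha)>0$ for the roots $\alpha$ of $\f u$. Let $\sigma$ be an irreducible unitary representation of $G_2$ with infinitesimal character $\lambda-\rho(\f u)+\rl$, whose annihilator is a maximal ideal. We say that
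\[
\pi(\lambda,\sigma)=\Ind_P^G\cR^s_{\f q}(\sigma),\qquad s=\dim(\f u\cap\f k_\C),
\]
is of \emph{Arthur type $\f l$}. Here $\cR^s_{\f q}$ is cohomological induction as in \cite{KV}.
\end{definition}

On the derived algebra of $\f g_2$, the representation $\sigma$ is special unipotent in the sense of \cite{BV}, attached to the principal nilpotent orbit in the dual of $\f l$. The representation $\pi(\lambda,\sigma)$ is unitary and of finite length (see Section \ref{sec:class}). Every Arthur packet is built from a unipotent one by the same two inductions \cite{AIMV}, which explains the name.

\begin{theorem}\label{thm:main}
Let $(H,\psi)$ be any datum for $G$. Every $\pi\in\op{supp}L^2(X,\psi)$ is a direct summand of a representation $\pi(\lambda,\sigma)$ of Arthur type $\f l$ with the following properties.
\begin{enumerate}
\item The largest dimension of a complex coadjoint orbit meeting $\Xi(H,\psi)$ equals $\dim\f g_\C/\f l$. If the generic element of $\Xi(H,\psi)$ is semisimple, then $\f l$ is conjugate to its centralizer.
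\item The elliptic parameter $\lambda_c$ lies in the asymptotic cone of $\cM(H,\psi)$. If $\psi=1$, this cone is the closure of $\mathrm{Ad}^*(G)\cdot i(\f g/\f h)^*$.
\end{enumerate}
\end{theorem}

In the setting of Harris and Oshima we thus have $\f l=\f l_X$ for every representation in the support. When $\f g_{2,\C}=\f l$, the representation $\sigma$ is a character, and $\pi(\lambda,\sigma)$ is the usual quantization of the orbit of $\lambda$, whether or not $\lambda$ is in the good range. By disintegration along orbits, the theorem also applies to the half densities on any real algebraic $G$-variety. That these spectra should have a single Arthur $\op{SL}_2$ was predicted from automorphic considerations by Clozel \cite{Cl} for reductive $H$, and by Sakellaridis and Venkatesh \cite{SV} for spherical $H$.

Theorem \ref{thm:main} gives necessary conditions only. We do not compute multiplicities, locate $\lambda_n$ in the momentum image, or name an Arthur packet containing $\pi$.

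\section{Unfolding and Standard Data}

Fix on $\f g$ the trace form $(\cdot,\cdot)$ of a faithful algebraic representation, and use it to identify $\f g$ with $\f g^*$. Let $(e,h,f)$ be an $\f{sl}_2$-triple in $\f g$, possibly zero, with $[h,e]=-2e$. Let $\f g_j$ denote the eigenspaces of $h$ (there will be no confusion with the Levi subalgebras of Definition \ref{def:arthur}). Let $\f i\subset\f g_1$ be isotropic for the form $(e,[\cdot,\cdot])$, and put $\f v=\f i+\f g_{\ge2}$ and $V=\exp\f v$. Let $S$ be the identity component of the real points of a reductive subgroup that centralizes the triple and preserves $\f i$. If $H=S\ltimes V$ is unimodular, we call
\[
H=S\ltimes V,\qquad \psi(s\exp x)=e^{i(e,x)}
\]
a \emph{standard datum}. Reductive subgroups are the case $e=0$, and Whittaker models are the case $S=\{1\}$. These are data of the kind studied in \cite{BZSV}, with no multiplicity one condition.

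\begin{theorem}\label{thm:unfold}
Let $(H,\psi)$ be a datum. Then $\Ind_H^G\psi$ is contained in a finitely iterated direct integral of representations
\[
\Ind_{MN}^G\Ind_{H'}^M\psi',
\]
where $MN$ is a parabolic subgroup and $(H',\psi')$ is a standard datum for $M$. Each piece satisfies $\cM(H'N,\psi')\subset\cM(H,\psi)$. If a $\mathbf G(\C)$-invariant set contains a dense Zariski open subset of $\Xi(H,\psi)$, then the pieces can be chosen so that it contains such a subset of each $\Xi(H'N,\psi')$.
\end{theorem}

\begin{theorem}\label{thm:standard}
Let $(H,\psi)$ be a standard datum. The generic element of $\Xi(H,\psi)$ is semisimple; let $\f l$ be its centralizer. Almost every $\pi$ in the decomposition of $L^2(X,\psi)$ is a summand of some $\pi(\lambda,\sigma)$ of Arthur type $\f l$, with $\lambda_c$ in the asymptotic cone of $\cM(H,\psi)$.
\end{theorem}

Section \ref{sec:unfold} proves Theorem \ref{thm:unfold} and deduces Theorem \ref{thm:main}. It adapts the deformation of Whittaker pairs due to Gomez, Gourevitch and Sahi \cite{GGS}, see also \cite{GGKPS}. Examples of $L^2$ unfolding appear in \cite[\S9.5]{SV}.

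The idea behind Theorem \ref{thm:standard} is to move each small parameter out along its ray, until unitarity alone determines the representation. Translation along a ray was used for discrete series in \cite{KKOS}. Two difficulties arise here: the translate might not live on $X$, and it might not be square integrable. Section \ref{sec:trans} overcomes the first by constructing differential operators on $X$ that do not kill the given representation. It uses Vogan's lowest $K$-type argument \cite{Vo81} and an inequality proved in Section \ref{sec:ineq}. The shape of these estimates was suggested by the work of Paradan and Vergne \cite{PV} and of McGerty and Nevins \cite{MN}. Section \ref{sec:heat} overcomes the second with the heat semigroup. Section \ref{sec:class} completes the proof, and Section \ref{sec:ex} contains examples.

\section{Proof of Theorem \ref{thm:unfold}}\label{sec:unfold}

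\begin{lemma}\label{lem:fourier}
Let $V$ be a unipotent subgroup normalized by $H$. Suppose that $[V,V]\subset H$ and that $\psi$ is trivial on $[V,V]$. Let $\mathcal A$ be the affine space of unitary characters of $V$ that agree with $\psi$ on $H\cap V$. Then
\[
\Ind_H^G\psi\simeq\int^\oplus_{\mathcal A/H}\Ind_{H_\varphi V}^G(\psi\varphi)\,d\varphi
\]
for the image of the Lebesgue class, where $H_\varphi$ is the stabilizer of $\varphi$. Moreover
\begin{equation}\label{eq:track}
\Xi(H_\varphi V,\psi\varphi)=\op{Ad}^*(V_\C)\{\xi\in\Xi(H,\psi)\mid \xi|_{\f v}=d\varphi\},
\end{equation}
and likewise for the imaginary points.
\end{lemma}

\begin{proof}
The Fourier transform identifies $\Ind_H^{HV}\psi$ with the half densities on $\mathcal A$. The group $V$ acts by multiplication, and $H$ acts by $\psi$ times its geometric action. This action is algebraic, so we may disintegrate along its orbits and then induce to $G$. For \eqref{eq:track}, note that $\exp x$, $x\in\f v$, fixes $\xi|_{\f v}$ and changes $\xi|_{\f h}$ by $\pm d\varphi([x,\cdot])$. These forms fill out the annihilator of $\f h_\varphi$ in $\f h^*$.
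\end{proof}

By \eqref{eq:track}, the last two assertions of Theorem \ref{thm:unfold} survive each use of the lemma, once we discard a proper algebraic subset of $\mathcal A$. They also survive conjugation, and passage to the identity component of $H$, which only enlarges the induced representation. We use no other operations.

A \emph{Whittaker pair} $(\gamma,e)$ consists of a semisimple $\gamma\in\f g$ with rational eigenvalues and an $e\in\f g$ with $[\gamma,e]=-2e$. Let $P_\gamma$ be the parabolic subgroup with Lie algebra $\f g^\gamma_{\ge0}$. Put $V_\gamma=\exp\f g^\gamma_{\ge2}$ and $\psi_e(\exp x)=e^{i(e,x)}$. Say that $(H,\psi)$ is \emph{subordinate} to $(\gamma,e)$ if $V_\gamma\subset H\subset P_\gamma$ and $\psi=\psi_e$ on $V_\gamma$. Since $H$ then fixes $\psi_e$,
\begin{equation}\label{eq:stab}
H\subset Z_G(\gamma,e)\ltimes\exp\f g^\gamma_{>0}.
\end{equation}
Every datum is subordinate to $(0,0)$. In any Whittaker pair we can write $\gamma=h+Z$, where $(e,h,f)$ is an $\f{sl}_2$-triple commuting with $Z$. We argue by induction on $\dim G$ and, for fixed $G$, by downward induction on the dimension of the orbit of $e$.

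\smallskip
\emph{First case: $Z$ is not central.} Put $\gamma_t=h+tZ$. Call $t>0$ critical if some joint eigenvector of $h$ and $Z$ with nonzero $Z$-eigenvalue has $\gamma_t$-eigenvalue $0$ or $2$. There are at most $2\dim\f g$ critical values, and $V_{\gamma_t}$ and $P_{\gamma_t}$ are constant between them.

Suppose the datum is subordinate to $(\gamma_{t_0},e)$ with $t_0>0$. The eigenvalues of $h$ on the centralizer $\f g_e$ are nonpositive. Hence $Z_G(\gamma_{t_0},e)$ is the product of $Z_G(h,Z,e)$ and a unipotent group on whose Lie algebra $Z$ is positive. By \eqref{eq:stab}, the datum is subordinate to $(\gamma_t,e)$ for $t$ slightly larger than $t_0$.

Let $t_1>t$ be the next critical value. Then $H\subset P_{\gamma_{t_1}}$ and $V_{\gamma_t}\subset V_{\gamma_{t_1}}$, and Lemma \ref{lem:fourier} applies to $V=V_{\gamma_{t_1}}$. The characters $\varphi$ are of the form $\psi_{e'}$, where $e'-e$ lies in the $Z$-negative part of $\f g^{\gamma_{t_1}}_{-2}$. The new data are subordinate to $(\gamma_{t_1},e')$. The decomposition $\f g=[e,\f g]\oplus\f g_f$ respects both gradings. Conjugating successively by exponentials of $Z$-negative eigenvectors in $\f g_0^{\gamma_{t_1}}$, we may therefore assume that $e'$ lies in the Slodowy slice $e+\f g_f$. If $e'\ne e$, its orbit has larger dimension and induction applies. If $e'=e$, we continue from $t_1$.

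Beyond the last critical value, $H$ lies in the proper parabolic subgroup $MN$ defined by $Z$, contains $N$, and $\psi$ is trivial on $N$. Then $\Ind_H^G\psi=\Ind_{MN}^G\Ind_{H\cap M}^M\psi$, and induction applies to $M$.

\smallskip
\emph{Second case: $Z$ is central.} We may take $\gamma=h$ and $H$ connected. Let $\bar H$ be the image of $H$ in the reductive group $C=Z_G(h,e)$. If $\bar H$ is not reductive, then by the theorem of Borel and Tits it lies in the parabolic subgroup of $C$ defined by a split cocharacter $Z'$ that is not central in $G$. The same holds if the center of $\bar H$ contains such a cocharacter. In both situations the datum is subordinate to $(h+tZ',e)$ for small $t>0$, and the first case applies.

Otherwise, after conjugation by $\exp\f g_{>0}$, we have $H=S\ltimes\exp(\f i+\f g_{\ge2})$ with $S\subset C$ reductive and $\f i\subset\f g_1$ stable under $S$. As $\psi$ is an additive character, it is trivial on $S$ and $\f i$ is isotropic. The form $d\psi|_{\f i}$ is $S$-invariant, so conjugation by an element of $\exp(\f g_1^S)$ makes it zero. The center of $S$ is compact modulo the center of $G$, so $H$ is unimodular. The datum is now standard.

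The number of steps is bounded in terms of $\dim G$. This proves Theorem \ref{thm:unfold}. \qed

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:standard}]
The set of $\pi$ satisfying the conclusion is closed in $\widehat G$. Indeed, a convergent sequence has bounded infinitesimal characters. After passing to a subsequence we may fix $P$, $\f q$ and $\f l$, and fix $\sigma$ up to twists by a convergent sequence of unitary characters $e^{\lambda_n}$ of $G_1$. For a test function $\phi$, the norm of $\pi(\lambda,\sigma)(\phi)$ is continuous in $\lambda_n$. So any limit is weakly contained in the limiting $\pi(\lambda,\sigma)$, and hence is a summand of it.

It thus suffices to treat the pieces of Theorem \ref{thm:unfold}. Parabolic induction from $M$ preserves Arthur type, and $\cM(H',\psi')\subset\cM(H'N,\psi')$. A generic element of $\Xi(H'N,\psi')=\Xi(H',\psi')+\f n_\C$ has an orbit of dimension $\dim\f m_\C/\f l+2\dim\f n=\dim\f g_\C/\f l$, and the centralizer of its semisimple part contains a conjugate of $\f l$. The last assertion of Theorem \ref{thm:unfold} now gives (1).
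\end{proof}

\section{An Inequality for Orthogonal Representations}\label{sec:ineq}

From now on Gothic letters denote complexified Lie algebras. Let $\f s$ be reductive, with an invariant form that is positive on the real span $\f t_{S,\R}$ of the cocharacters of a maximal torus. Let $E$ be an algebraic orthogonal $\f s$-module with generic stabilizer $\f s_*$. For $\beta\in\f t_{S,\R}$ put
\[
\phi(\beta)=\tfrac14\sum_{\alpha}|\alpha(\beta)|-\tfrac14\sum_{\gamma}|\gamma(\beta)|,
\]
where $\alpha$ runs over the roots of $\f s$ and $\gamma$ over the weights of $E$, with multiplicity.

\begin{lemma}\label{lem:ineq}
We have $\phi(\beta)\le|\rho_{\f s_*}|\,|\beta|$ for all $\beta$.
\end{lemma}

The case of abelian $\f s_*$ is Conjecture 2.10 of \cite{BK3}.

\begin{proof}
Pass to a compact form $S_c$ acting on a Euclidean form $E_\R$, and use induction on $\dim S_c$. Let $c$ be the maximum of $\phi$ on the unit sphere. We may assume $c>0$. Choose $\beta$ maximizing $\phi-\frac12|\cdot|^2$, so that $|\beta|=c$ and $\phi(\beta)=c^2$.

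Suppose that $\beta$ kills a vector $v\in E_\R$ that is not killed by $\f s$. The slice representation $E_v$ of the stabilizer $\f s_v$ has the same generic stabilizer, and $E\simeq E_v\oplus\f s/\f s_v$. So $\phi$ restricts to the corresponding function for $(\f s_v,E_v)$. Since $\beta\in\f s_v$, induction applies.

Otherwise, discard the trivial summand of $E$. Then no weight of $E$ vanishes on $\beta$. Let $\rho_+$ and $\rho_E$ be the half sums of the roots and of the weights that are positive on $\beta$. For small $\beta'$,
\[
\phi(\beta+\beta')=\phi(\beta)+(\rho_+-\rho_E,\beta')+\tfrac14\sum_{\alpha(\beta)=0}|\alpha(\beta')|.
\]
Maximality, applied to $\pm\beta'$, shows that $\beta$ is regular and that $\beta=\rho_{\f s}-\rho_E$. Now $\rho_E$ is a weight of the spin module of $E$, so it is integral on coroots. Hence $(\beta,\alpha^\vee)\ge1$ for each simple root $\alpha$, and $\beta-\rho_{\f s}$ is dominant. Its central component is that of $\beta$, so $(\beta-\rho_{\f s},\beta)\ge0$. But this number is $-(\rho_E,\beta)$, which is negative unless $E=0$. Therefore $\f s_*=\f s$ and $c=|\rho_{\f s}|$.
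\end{proof}

\section{Translation Operators}\label{sec:trans}

In Sections \ref{sec:trans}--\ref{sec:class} the datum is standard. We write $\psi$ also for $d\psi$, and rescale $e$ over $\C$ so that $\Xi=e+\f h^\perp$. In this section $S$ and $V$ denote the complex groups.

Let $\f t\supset\f t_S$ be a Cartan subalgebra of $\f g$, identified with its dual, with Weyl group $W$. Real and imaginary parts refer to the real span $\f t_\R$ of the weights. Let $F_\mu$ be the irreducible $\mathbf G$-module with extremal weight $\mu$. Let $C\in Z(\f g)$ be the Casimir element, normalized to act by $(y,y)$ at infinitesimal character $y$. We often use Kostant's theorem \cite{Kos}: if $Y$ has infinitesimal character $y$ and $Z\in Z(\f g)$, then $\prod_\gamma(Z-Z(y+\gamma))$ kills $Y\otimes F$. The product is over the distinct weights of $F$.

\subsection{Whittaker modules}
Put $\cU=U(\f g)\otimes_{\f h}\C_\psi$. Consider $(\f g,S)$-modules $Y$ on which the operators $x-\psi(x)$, $x\in\f v$, are locally nilpotent. Let $\Wh Y$ be the joint kernel of these operators, and put $Y^{\f h}=(\Wh Y)^S$. We use the following facts from \cite[Lemma 2.1 and \S\S5--6]{GG}. The proofs there need only that $\op{ad}e$ is injective on $\f v$ and that the Kazhdan action contracts $e+\f v^\perp$ to $e$.

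If $E$ is an $S$-stable, $h$-stable complement of $[\f v,e]$ in $\f h^\perp$, then the action map
\begin{equation}\label{eq:slice}
V\times(e+E)\longrightarrow e+\f h^\perp
\end{equation}
is an isomorphism. The higher cohomology of $\f v$ in $Y\otimes\C_{-\psi}$ vanishes. In particular $\Wh Y$ and $Y^{\f h}$ are exact in $Y$. Filtering $F$ by $h$-weights then shows that $\Wh(Y\otimes F)\simeq\Wh(Y)\otimes F$ as $S$-modules. For the Kazhdan filtration, $\op{gr}\cU=\C[e+\f h^\perp]$, and $\op{gr}\Wh Y=(\op{gr}Y)^V$ for every quotient $Y$ of $\cU\otimes F$.

As a virtual $S$-module, $E=\f g-\f s-(\f v+\f v^*)$. Hence $E$ is orthogonal. Let $\beta\in\f t_{S,\R}$, and let $\f m+\f u$ be the parabolic subalgebra that it defines. Since $H$ is unimodular, the function of Section \ref{sec:ineq} is
\begin{equation}\label{eq:phi}
\phi(\beta)=2\rho(\f u\cap\f h)(\beta)-\rho(\f u)(\beta).
\end{equation}

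\subsection{Knop's theorems}
Let $X'$ be the quotient of $\mathbf G$ by the unimodular group $S\ltimes\ker\psi_0|_V$. We apply to $X'$ the results of Knop \cite{Kn90,Kn94a,Kn94b}, see also \cite[Theorem 1.2 and \S3]{HO}. They provide a Levi subalgebra $\f l\supset\f t$ and a rational subspace $\f a$ of its center, with centralizer $\f l$, such that the following hold.
\begin{enumerate}
\item[(K1)] A generic point of $T^*X'$ is conjugate to one whose moment lies in $\f a$ and has centralizer $\f l$, and whose stabilizer lies between $[\f l,\f l]$ and $\f l$.
\item[(K2)] The algebra of invariant differential operators on $X'$ has a central subalgebra $\cZ\simeq\C[\f a]^{W_X}$, through which $Z\in Z(\f g)$ acts as $z\mapsto Z(z+\rl)$. Here $W_X$ is a reflection group on $\f a$, induced by elements of $W$ that preserve $\f a$ and fix $\rl$.
\item[(K3)] Let $J\subset U(\f g)$ be the kernel of the action on $X'$. The associated variety of a primitive ideal containing $J$ has dimension at most $\dim\f g/\f l$.
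\end{enumerate}
Up to scaling, a generic cotangent vector at the base point lies in $e+\f h^\perp$. So (K1) gives the first assertion of Theorem \ref{thm:standard}. Together with \eqref{eq:slice} and Lemma \ref{lem:ineq}, it also gives
\begin{equation}\label{eq:bound}
\phi(\beta)\le|\rl|\,|\beta|.
\end{equation}

The algebra $\cZ$ acts on $\cU$ by endomorphisms. It acts faithfully, because $\exp(\C h)$ acts on $X'$, fixes $\cZ$, and rescales $\psi$. As $\op{gr}\cU$ is a domain, $\cU$ is torsion free over $\cZ$. Since $\C[\f a]$ is finite and free over $\cZ$, the module $\tU=\cU\otimes_{\cZ}\C[\f a]$ is torsion free over $\C[\f a]$. Let $\zeta$ be the tautological point of $\f a$. For a weight $\mu$, let $\tU(\mu)\subset\tU\otimes F_\mu$ be the submodule on which $Z(\f g)$ acts through $\zeta+\rl+\mu$. Let $\pr$ be the orthogonal projection onto $\f a^\perp\subset\f t$.

\begin{lemma}\label{lem:pure}
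If $(\tU(\mu)\otimes F)^{\f h}\ne0$, then $F$ has a weight $\gamma$ with $|\pr(\rl+\mu+\gamma)|=|\rl|$. If there is only one such weight, then $Z(\f g)$ acts on this space through $\zeta+\rl+\mu+\gamma$.
\end{lemma}

\begin{proof}
By torsion freeness we may work over the fraction field of $\C[\f a]$. There $\tU(\mu)\otimes F$ is a sum of generalized eigenspaces, for the characters $\zeta+\rl+\mu+\gamma$. An $\f h$-eigenvector generates a quotient of $\cU$. So such vectors can occur only if $\f a+\rl+\mu+\gamma=w(\f a+\rl)$ for some $w\in W$. Comparing the distances of these affine spaces from the origin gives the first claim. Under the second hypothesis the character that occurs is a simple root in Kostant's theorem.
\end{proof}

\subsection{The $S$-types of the translates}
Fix $z\in\f a$ and put $\chi=z+\rl$. Let $Y$ be a nonzero quotient of $\cU$ on which $\cZ$ acts through $z$. It is then a quotient of $\tU$ on which $\C[\f a]$ acts through $z$. Choose positive roots making $\re\chi$ dominant. Let $\Lambda^+$ be the semigroup of dominant weights of $\mathbf G$ fixed by the stabilizer of $\re\chi$. For $\mu\in\Lambda^+$, $y\in W\chi$ and a weight $\gamma$ of $F_\mu$, we have
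\begin{equation}\label{eq:norm}
|\re y+\gamma|\le|\re\chi+\mu|,
\end{equation}
with equality only if the pair $(\re y,\gamma)$ is $W$-conjugate to $(\re\chi,\mu)$. For $y=\chi$, equality forces $\gamma=\mu$.

Let $Y(\mu)$ be the summand of $Y\otimes F_\mu$ with infinitesimal character $\chi+\mu$. As $\chi$ and $\chi+\mu$ are dominant and have the same stabilizer, this translation functor is an equivalence of categories \cite[Ch.~VII]{KV}. In particular $Y(\mu)\ne0$. By Kostant's theorem and torsion freeness, the operator $\prod_{\gamma\ne\mu}\bigl(C-C(\zeta+\rl+\gamma)\bigr)$ maps $\tU\otimes F_\mu$ into $\tU(\mu)$. By \eqref{eq:norm} it acts on $Y(\mu)$ by a nonzero scalar. Hence $\tU(\mu)$ maps onto $Y(\mu)$.

Let $\Sigma$ be the set of pairs $(\mu,\tau)$ such that $\mu\in\Lambda^+$ and $\tau$ is a highest weight of $S$ in $\Wh Y(\mu)$.

\begin{lemma}\label{lem:cones}
There are rational polyhedral cones, taken from a finite list independent of $z$ and $Y$, such that $\Sigma$ lies within bounded distance of their union. If $p$ is a rational point of one of them, then $kp\in\Sigma$ for all positive multiples $k$ of an integer depending only on $p$ and the cone.
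\end{lemma}

\begin{proof}
The Cartan product makes $R=\bigoplus_{\mu\in\Lambda^+}F_\mu$ a finitely generated algebra,and only finitely many such algebras occur. By \eqref{eq:norm}, the kernel of $\cU\otimes R\to\bigoplus Y(\mu)$ is a submodule for both $\f g$ and $R$. So $\bigoplus\op{gr}Y(\mu)$ is a quotient ring of $\C[e+\f h^\perp]\otimes R$. By \eqref{eq:slice}, $\bigoplus\op{gr}\Wh Y(\mu)$ is an $S$-equivariant quotient ring of $\C[E]\otimes R$.

The highest weight vectors of $S$ in $\C[E]\otimes R$ form an algebra with finitely many homogeneous generators $a_i$. The set $\Sigma$ consists of the weights of the monomials in the $a_i$ that survive in the quotient. For each set $I$ such that $\prod_{i\in I}a_i$ is not nilpotent in the quotient, take the cone spanned by the weights of the $a_i$, $i\in I$. All monomials in these $a_i$ survive. In any surviving monomial, the indices with sufficiently large exponent form such a set $I$.
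\end{proof}

\begin{lemma}\label{lem:small}
One of these cones contains a point $(\re\chi,\beta)$ with $|\beta|\le|\rl|$.
\end{lemma}

\begin{proof}
Choose $\mu_n\in\Lambda^+$ with $\mu_n=n\re\chi+O(1)$, and put $Y_n=Y(\mu_n)$. Let $\tau_n$ be a highest weight in $\Wh Y_n$ minimizing $|\tau_n+\rho_{\f s}|$. The image of $1\otimes F_{\mu_n}$ in the ring above is nonzero, so $\tau_n=O(n)$. Along a subsequence, $\tau_n/n\to\beta$, and $(\re\chi,\beta)$ lies in one of the cones. Suppose $\beta\ne0$. By \eqref{eq:bound} it suffices to show that $|\beta|^2\le\phi(\beta)$.

Let $\f m+\f u$ be defined by $\beta$. Superscripts will refer to eigenvalues of $\beta$, so that $\f s^{>0}=\f s\cap\f u$. Put $\f n=\f u+\f v^0$. All homology below has coefficients twisted by $-\psi$. By ``type'' we mean an irreducible representation of $Z_S(\beta)$.

\smallskip
\emph{Step 1. For large $n$, the image of $H_*(\f n,\cU\otimes F_{\mu_n})$ in $H_*(\f n,Y_n)$ contains a nonzero vector of $\beta$-weight $(\tau_n,\beta)+O(1)$.}

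Up to a shift of degree and a twist by a character, $H_*(\f s^{>0}+\f v,Y_n)$ is $H_*(\f s^{>0},\Wh Y_n)$. A vector of highest weight $\tau_n$, tensored with $\bigwedge^{\rm top}\f s^{>0}$, is a nonzero class there. By exactness it lifts to $\cU\otimes F_{\mu_n}$.

Let $B$ be a fixed finite dimensional $Z_S(\beta)$-module with positive $\beta$-weights. For large $n$, the type of our class does not occur in $H_*(\f s^{>0},\Wh Y_n)\otimes B$. For otherwise, by Kostant's description of this homology, there would be a highest weight $\tau'$ in $\Wh Y_n$ and a weight $b$ of $B$ with
\[
|\tau'+\rho_{\f s}|=|\tau_n+\rho_{\f s}-b|<|\tau_n+\rho_{\f s}|.
\]

We now pass from $\f s^{>0}+\f v$ to $\f n$ by finitely many exchanges, each replacing a subalgebra $\f c+\f x$ by a subalgebra $\f c+\f y$. First, for the positive eigenvalues $j$ of $\beta$ on $\f g_1$ in decreasing order, take
\[
\f c=\f s^{>0}+\f g_{\ge2}+\f i^{>-j}+\f g_1^{>j},\qquad \f x=\f i^{-j},\qquad \f y=\f g_1^{j}.
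\]
Then let $t$ increase from $0$ to $\infty$, and grade $\f g$ by $h+t\beta$. Whenever the part of degree $1$ has nonzero $\beta$-weights, let $\f x$ and $\f y$ be its $\beta$-negative and $\beta$-positive parts. Let $\f c$ be the sum of $\f s^{>0}$, $\f i^0$ and the part of degree greater than $1$.

In each exchange, $\f c$ is an ideal in $\f c+\f x+\f y$ with abelian quotient, and $\psi=(e,\cdot)$ vanishes on $[\f c,\f c+\f x+\f y]$. The form $(e,[\cdot,\cdot])$ vanishes on $\f x\times\f x$ and on $\f y\times\f y$. It embeds $\f x$ in the dual of $\bar{\f y}=(\f y+\f c)/\f c$, because $\op{ad}e$ is injective on $\f x\subset\f v$. Let $\f y'\subset\bar{\f y}$ be the annihilator of $\f x$. Its $\beta$-weights are positive.

Thus $\f x$ and a complement of $\f y'$ generate a Weyl algebra acting on $H_q(\f c,Y_n)$, and $\f x$ acts locally nilpotently. By Kashiwara's lemma, $H_q(\f c,Y_n)=K_q\otimes S(\bar{\f y}/\f y')$, where $K_q$ is the joint kernel of $\f x$. The Hochschild--Serre spectral sequence identifies $H_*(\f c+\f x,Y_n)$ with $K_*$, up to shift and twist. It also gives
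\[
E^2_{p,q}=H_p(\f y',K_q)\Longrightarrow H_{p+q}(\f c+\f y,Y_n).
\]
So there is a map $K_*\to H_*(\f c+\f y,Y_n)$, natural in the module. The types of its target occur in $K_*\otimes\bigwedge\f y'$, and those of its kernel occur in $K_*\otimes\bigwedge^{\ge1}\f y'$. By the observation about $B$, our class survives every exchange. This proves Step 1.

\smallskip
\emph{Step 2.} As a module for $\f m+\f u$, $\cU$ has a filtration whose quotients are induced from the modules $S^j\bigl(\f g/(\f m+\f u+\f h)\bigr)\otimes\C_\psi$ for $(\f m+\f u)\cap\f h$. These have nonpositive $\beta$-weights. By Shapiro's lemma, the $\beta$-weights of $H_*(\f u,\cU)$ are at most $2\rho(\f u\cap\f h)(\beta)$. By the Casselman--Osborne theorem, $Z(\f g)$ acts on $\f u$-homology through $Z(\f m)$. If we write the characters of $Z(\f m)$ as $y+\rho(\f u)$, then \eqref{eq:phi} says that $(y,\beta)\le\phi(\beta)$ on $H_*(\f u,\cU)$.

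Filter $F_{\mu_n}$ by $\beta$-weights, use the spectral sequence for $\f u\subset\f n$, and apply Kostant's theorem for $\f m$. On the image in Step 1, the center $Z(\f g)$ of the factor $\cU$ acts through $\chi$. So a character $y_n+\rho(\f u)$ of $Z(\f m)$ occurring in that image satisfies
\[
y_n=y+\gamma\in W(\chi+\mu_n),\qquad y\in W\chi,\qquad (y,\beta)\le\phi(\beta),
\]
for some weight $\gamma$ of $F_{\mu_n}$. This is the equality case of \eqref{eq:norm}, so $\gamma=n\re y+O(1)$. Therefore
\[
(\tau_n,\beta)=(y_n,\beta)+O(1)\le n\phi(\beta)+O(1).
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{proposition}\label{prop:trans}
There is a finite family $\mathcal P$ of closed rational polyhedra in $\f a_\R$ with the following property. For each $z$ and $Y$, some member of $\mathcal P$ contains $\re z$ and satisfies the following. If $\nu$ is a rational point of it, $k$ is a positive multiple of an integer depending only on $\nu$, and $\mu=k(\nu+\rl)$, then $\mu\in\Lambda^+$ and
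\[
\mathcal D_k(\nu)=\bigl(\tU(\mu)\otimes F_{k\rl}^*\bigr)^{\f h}
\]
has nonzero image in $Y(\mu)\otimes F^*_{k\rl}$. Moreover $Z(\f g)$ acts on $\mathcal D_k(\nu)$ through $\zeta+\rl+k\nu$.
\end{proposition}

\begin{proof}
Let $(\mu',\tau)$ be a rational point of the cone in Lemma \ref{lem:small}, and let $k$ be sufficiently divisible. The $S$-type $k\tau$ occurs in $\Wh Y(k\mu')$. It also occurs in $F_{k\tau}$, since an extremal vector of weight $k\tau$ is a highest weight vector for $S$. Hence $(Y(k\mu')\otimes F_{k\tau}^*)^{\f h}\ne0$, and its elements lift to $\tU(k\mu')\otimes F^*_{k\tau}$.

Apply Lemma \ref{lem:pure} and let $k\to\infty$. We find that $\pr\mu'$ lies in the projection of the convex hull of $W\tau$. By continuity this holds on the whole cone. At the point $(\re\chi,\beta)$ we have $\pr\re\chi=\rl$ and $|\beta|\le|\rl|$, which forces $\beta\in W\rl$.

Take the polyhedron of all $\nu\in\f a_\R$ such that $(\nu+\rl,\beta)$ lies in the cone. Only finitely many polyhedra arise in this way. The first paragraph, with $(\mu',\tau)=(\nu+\rl,\beta)$, gives the nonvanishing. Finally, a weight $\gamma$ of $F^*_{k\rl}$ satisfies $|(k+1)\rl+\pr\gamma|=|\rl|$ only if $\gamma=-k\rl$. So the last claim follows from Lemma \ref{lem:pure}.
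\end{proof}

\section{Unitarity of the Translates}\label{sec:heat}

Let $K\subset G$ be a maximal compact subgroup, and let $\mathcal S=C_c^\infty(X,\psi)$. By \cite{Be} we can write
\[
L^2(X,\psi)=\int_\Omega^\oplus\cH_\omega\,dm(\omega),
\]
where $\cH_\omega$ is a multiple of an irreducible representation $\pi_\omega$, and the decomposition is given by continuous $G$-maps $P_\omega\colon\mathcal S\to\cH_\omega$ with dense image.

By uniqueness of the decomposition over $\widehat G$, invariant differential operators act on $P_\omega\mathcal S$, compatibly with formal adjoints. The elements of $\cZ$ commute with their adjoints and are integral over $Z(\f g)$. So they act semisimply, with orthogonal eigenspaces. We may therefore take $\Omega$ to consist of distinct pairs $(\pi_\omega,W_Xz)$, where $\cZ$ acts on $\cH_\omega$ through $z\in\f a$. We call $z$ a \emph{parameter} of $\omega$. The infinitesimal character of $\pi_\omega$ is $z+\rl$. We discard null sets of $\Omega$ freely, and take $m$ finite.

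The adjoint on $Z(\f g)$ corresponds to an involution $y\mapsto A_0\bar y$ of $\f t/W$, where $A_0$ is a rational isometry. Call its fixed points \emph{Hermitian}. The involution preserves the image of $\f a+\rl$, so some $A\in WA_0$ stabilizes $\f a+\rl$. The adjoint acts on the normalization of the image of $Z(\f g)$, which lies in $\cZ$, by $z\mapsto A\bar z$. Hence each parameter satisfies
\begin{equation}\label{eq:herm}
A\bar z=z
\end{equation}
for some $A$ in the finite set of elements of $WA_0$ that preserve $\f a$ and fix $\rl$.

For a $K$-type $\delta$, let $\Omega_\delta$ be the set of $\omega$ such that $\pi_\omega$ contains $\delta$. By the Langlands classification and unitarity, $\re z$ is bounded on $\Omega_\delta$. Let $\cL\subset\f t_\R$ be a $W$-stable lattice. Below, $\pi_\omega$ also denotes the Harish-Chandra module.

\begin{proposition}\label{prop:heat}
Let $r>0$, and suppose that $\re z\in\cL$ for almost every $\omega\in\Omega_\delta$ with $|\re z|>r$. Let $z_0\in\f a_\R$ have norm $r$. Then there are a neighborhood $O'$ of $z_0$ and a rational $\nu\in\f a_\R$, with the same centralizer as $z_0$, such that the following holds.

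For almost every $\omega\in\Omega_\delta$ with a parameter $z$ satisfying $\re z\in O'$ and $|\re z|\le r$, and for all large and sufficiently divisible $k$, the module
\[
\pi_\omega(\mu)\otimes F_{k\rl}^*,\qquad \mu=k(\nu+\rl),
\]
contains some $\pi_{\omega'}$, $\omega'\in\Omega$, with infinitesimal character $z+\rl+k\nu$. If $z_0$ is rational, we may take $\nu=z_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: choices.} Enlarge $\mathcal P$ by the root hyperplanes, and by the fixed spaces in $\f a_\R$ of the elements of $W_X$ and of the maps $A$. Let $O$ be a ball around $z_0$ that misses the members of $\mathcal P$ not containing $z_0$, and that meets $wO$, $w\in W_X$, only if $wz_0=z_0$. Choose a rational $\nu\in O$ lying in all members that contain $z_0$. If $\nu$ is close enough to $z_0$, there is an $\varepsilon>0$ such that
\[
(y,\nu)\le(z_0,\nu)-2\varepsilon\quad\text{whenever}\quad |y|\le r,\ y\notin O.
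\]
Let $O'=\{y\in O\mid(y,\nu)>(z_0,\nu)-\varepsilon\}$. Put
\[
x(z)=C(z+\rl+k\nu),\qquad x_1=r^2+2k\bigl((z_0,\nu)-2\varepsilon\bigr)+k^2|\nu|^2+|\rl|^2.
\]
Let $z$ be a parameter with $|\re z|\le r$. If $\re z\notin O$, then $\re x(z)\le x_1$. If $\re z\in O$, the map $A$ in \eqref{eq:herm} fixes $\nu$. Then
\[
y_\omega=W(z+\rl+k\nu)
\]
is Hermitian, and $x(z)$ is real. The point $y_\omega$ is the same for all parameters of $\omega$ with real part in $O$. If $\re z\in O'$, then $x(z)>x_1$ for large $k$.

\smallskip
\emph{Step 2: operators.} Put $F=F_\mu\otimes F^*_{k\rl}$. We identify $\cU$ with the distributional sections supported at the base point. Then $(\cU\otimes F)^{\f h}$ is the space of equivariant differential operators $\mathcal S\to\mathcal S\otimes F$. Let $D\in\mathcal D_k(\nu)$, and write $D=\sum D_i\otimes g_i$ with $D_i\in(\cU\otimes F)^{\f h}$ and $g_i\in\C[\f a]$. Summing over $W_X$ gives an operator $D^\natural=\sum D_i\cdot\sum_w wg_i$. For a parameter $z$ of $\omega$,
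\[
(P_\omega\otimes1)D^\natural=\sum_{w\in W_X}T_{\omega,wz},\qquad
T_{\omega,z}=\sum_i g_i(z)(P_\omega\otimes1)D_i .
\]

The map $P_\omega$ corresponds to a distribution vector, which generates a quotient $Y$ of $\cU$. The map $T_{\omega,z}$ corresponds to the image of $D$ in $Y\otimes F$. So the image of $T_{\omega,z}$ has infinitesimal character $z+\rl+k\nu$. On $K$-finite vectors it lies in the part of $\cH_\omega\otimes F_\mu$ with infinitesimal character $z+\rl+\mu$, tensored with $F^*_{k\rl}$.

Let $T_\omega$ be the sum of the $T_{\omega,wz}$ with $\re wz\in O$. If $\re z\in O$, Proposition \ref{prop:trans} applies to $\nu$ and gives a $D$ with $T_{\omega,z}\ne0$. Multiply it by a polynomial that vanishes on $W_Xz\setminus\{z\}$ and not at $z$. Then $T_\omega\ne0$. It is enough to consider $D$ in a countable basis.

\smallskip
\emph{Step 3: an identity of measures.} By hypothesis and \eqref{eq:herm}, the $\omega\in\Omega_\delta$ with $|\re z|>r$ have parameters in finitely many complex affine spaces $\ell+\ker(A+1)|_{\f a}$, where $A\ell=\ell$ and $|\ell|>r$. Every point of these spaces has real part of norm greater than $r$. So there are finitely many $p\in Z(\f g)$ that vanish at the corresponding infinitesimal characters, and have no common zero $z+\rl$ with $|\re z|\le r$.

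Fix such a $p$. Let $u=pf\otimes v$, where $f\in\mathcal S$ has $K$-type $\delta$ and $v\in F$. Put $u_\omega=(P_\omega\otimes1)u$; it vanishes unless $\omega\in\Omega_\delta$ and $|\re z|\le r$. Give $F$ a $K$-invariant inner product, and let $u'\in\mathcal S$ be the image of $u$ under the formal adjoint of $D^\natural$. For $g\in\mathcal S$ and $a\in G$,
\[
\langle a\cdot g,u'\rangle=\int_\Omega\sum_w\langle a\cdot T_{\omega,wz}g,u_\omega\rangle\,dm(\omega).
\]

Suppose $g$ is $K$-isotypic. On its $K$-type, $C$ differs by a constant from the Laplacian of a Riemannian metric on $G$ invariant under $K$ on both sides and under $G$ on one side. The heat kernel of this Laplacian decays faster than any exponential \cite{Ne}. So we may integrate the last identity against it. The integrals converge absolutely, since the $g_i$ are polynomials and all vectors are smooth. We obtain, for $t>0$,
\[
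\langle e^{tC}g,u'\rangle=\int_\Omega\sum_we^{tx(wz)}\langle T_{\omega,wz}g,u_\omega\rangle\,dm(\omega)
=\int e^{tC(y_\omega)}\langle T_\omega g,u_\omega\rangle\,dm(\omega)+O(e^{tx_1})
\]
as $t\to\infty$. Let $\kappa$ be the image of $\langle P_\omega g,P_\omega u'\rangle\,dm$ under the infinitesimal character. Let $\kappa'$ be the image of $\langle T_\omega g,u_\omega\rangle\,dm$ under $\omega\mapsto y_\omega$. Both are finite measures on the Hermitian set.

A finite measure on a half line $(-\infty,b]$ whose Laplace transform is $O(e^{tx_1})$ vanishes on $(x_1,\infty)$, because its Cauchy transform is holomorphic to the right of $x_1$. Hence $\kappa$ and $\kappa'$ give the same mass to $\{C>x_1\}$. Replacing $g$ by $Zg$, we see that they give the same integral over this set to every $Z\in Z(\f g)$. On this set both measures have bounded support, and $Z(\f g)$ is closed under complex conjugation. By the Stone--Weierstrass theorem, $\kappa=\kappa'$ on $\{C>x_1\}$.

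\smallskip
\emph{Step 4: disintegration.} The two maps to $\f t/W$ have finite fibers. So for almost every $\omega_0$ with $C(y_{\omega_0})>x_1$ there is an identity
\begin{equation}\label{eq:fiber}
\sum_{\omega'}c_{\omega'}\langle P_{\omega'}g,P_{\omega'}u'\rangle
=\sum_{\omega}c'_\omega\langle T_\omega g,u_\omega\rangle,\qquad c'_{\omega_0}>0 .
\end{equation}
Here $\omega'$ runs over the points with infinitesimal character $y_{\omega_0}$, and $\omega$ over those with $y_\omega=y_{\omega_0}$. The identity holds first for countably many $f$ and $g$, and then by continuity for all $f$ of type $\delta$ and all $K$-finite $g$.

Choose $p$ not vanishing on $\pi_{\omega_0}$. Let $\mathcal N$ be the module of $K$-finite $g$ killed by all the $P_{\omega'}$. The finitely many $\cH_\omega$ are pairwise disjoint under $G$ and $\cZ$. So the tuples $(P_\omega f)_\omega$ are dense in $\bigoplus\cH_\omega(\delta)$. By \eqref{eq:fiber}, $T_{\omega_0}\mathcal N$ is orthogonal to $\cH_{\omega_0}(\delta)\otimes F$. As it is a $\f g$-submodule and $\cH_{\omega_0}(\delta)$ generates $\cH_{\omega_0}$, it is zero.

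The image of the $K$-finite vectors under $T_{\omega_0}$ is therefore a subquotient of a direct sum of copies of the $\pi_{\omega'}$. For suitable $D$ it is nonzero, and so contains one of them.
\end{proof}

\section{Proof of Theorem \ref{thm:standard}}\label{sec:class}

We recall three facts about an irreducible unitary representation $\pi'$.
\begin{enumerate}
\item[(U1)] Identify $\f t$ with the $\theta$-stable Cartan subalgebra that carries its Langlands parameter. The infinitesimal character is $\Lambda+\xi$, where $\theta\Lambda=\Lambda$, $4\Lambda$ is a weight of $\mathbf G$, $\theta\xi=-\xi$ and $|\re\xi|\le|\rho|$. Some $w\in W$ fixes $\Lambda$ and sends $\xi$ to $-\bar\xi$. The lowest $K$-types have an extremal weight within a fixed distance of $\Lambda$ \cite{Vo81,Kna}.
\item[(U2)] We have $\pi'=\Ind_P^G\pi_1$, where the Levi factor $G_1$ of $P$ is the centralizer of $\im\xi$ and $\pi_1$ is irreducible and unitary \cite[Theorem 16.10]{Kna}.
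\item[(U3)] Suppose that $\Lambda$ is within a given distance of $k\nu$, where $\theta\nu=\nu$ and $k$ is large. Then $\pi_1=\cR^s_{\f q}(\sigma')$, where $\f q\subset\f g_1$ is defined by $\nu$, and $\sigma'$ is irreducible, unitary and in the good range \cite[Theorems 1.2, 1.3]{Vo84}, \cite[Ch.~XI]{KV}.
\end{enumerate}

\subsection{The real parts of the parameters}
Let $\cL$ be the lattice generated by the projections of $\frac14$ times the weight lattice to the centers of the Levi subalgebras containing $\f t$. We claim that $\re z\in\cL$ almost everywhere.

If not, fix $\delta$ such that the set of $\omega\in\Omega_\delta$ with $\re z\notin\cL$ has positive measure. Let $r>0$ be the essential supremum of $|\re z|$ on this set. Choose $z_0$ of norm $r$ in the essential range of $\re z$ on it, and apply Proposition \ref{prop:heat}. For almost every relevant $\omega$, we obtain unitary representations with infinitesimal character
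\[
z+\rl+k\nu=\Lambda+\xi
\]
for arbitrarily large $k$. Since $\re\xi$ is bounded, $\Lambda=k\nu+O(1)$. For large $k$ it follows that $\theta\nu=\nu$, and that the element $w$ of (U1) fixes $\nu$. So $w$ fixes the center $\f z$ of the centralizer of $\nu$, and $\re\xi$ is orthogonal to $\f z$. Hence the projection of $\re z$ to $\f z$ lies in $\cL$.

Now $z_0\in\f z$. Therefore $z_0\in\cL$, and for $\re z$ near $z_0$ this projection equals $z_0$. As $|\re z|\le|z_0|$, we get $\re z=z_0\in\cL$. This contradicts the choice of $z_0$ and proves the claim.

We may now apply Proposition \ref{prop:heat} to every $\delta$ and every nonzero $z_0\in\cL\cap\f a$, with $\nu=z_0$. Fix a typical $\omega$. Write $\pi=\pi_\omega$, $z_0=\re z$ and $\chi=z+\rl$. If $z_0\ne0$, then for infinitely many $k$ we have a representation in the spectrum
\begin{equation}\label{eq:far}
\pi'_k\subset\pi(\mu)\otimes F^*_{k\rl},\qquad \mu=k\re\chi,
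\end{equation}
with infinitesimal character $\chi+kz_0$. By (U2) and (U3), $\pi'_k=\Ind_P^G\cR^s_{\f q}(\sigma_k)$, where the Levi factor $\f g_2$ of $\f q$ is the centralizer of $z$. Under the identification in (U1), $z$ becomes an element $\lambda\in i\f g_\R^*$ with $\lambda_c=z_0$ and $\lambda_n=i\im z$.

Only finitely many irreducible representations have a given infinitesimal character. So along a subsequence $P$ and $\f q$ are fixed, and $\sigma_k=\sigma\otimes\C_{kz_0}$ for a fixed unitary $\sigma$ with infinitesimal character $\lambda-\rho(\f u)+\rl$. If $z_0=0$, we simply write $\pi=\Ind_P^G\sigma$ by (U2), and put $\pi'_k=\pi$ and $\f q=\f g_1$.

\subsection{The representation $\sigma$ is unipotent}
We write $\op{pro}$ for produced modules, including the usual shifts. Thus $\cR^s_{\f q}=\Gamma^s\circ\op{pro}_{\f q}$, where $\Gamma^s$ is the derived Zuckerman functor. Let $J_1\subset U(\f g_1)$ be the intersection of the annihilators of the $\cR^s_{\f q}(\sigma_k)$. We claim that $J_1$ kills $N=\op{pro}_{\f q}(\sigma_k)$ for large $k$. This is clear if $z_0=0$. Otherwise we use the transfer argument of Enright and Wallach \cite{EW}.

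Let $B$ be a finite dimensional $\op{Ad}$-stable subspace generating $J_1$, and let $\alpha\colon B\otimes N\to N$ be the action map. Then $\Gamma^s\alpha$ is the action of $B$ on $\Gamma^sN$, which is zero. Put $K_j=K\cap G_j$. Fix a $K_2$-type $\sigma^0$ of $\sigma$. Compose $\alpha$ with the natural map to the $\f k_1$-module $N_0$ produced from $\sigma^0\otimes\C_{kz_0}$ along $\f q\cap\f k_1$.

The $\f k_1$-module $B\otimes N$ is filtered by modules produced from $K_2$-types $\tau\otimes\C_{kz_0}$, where $\tau(z_0)$ is bounded below independently of $k$. For large $k$, such a module can share an infinitesimal character with $N_0$ only through the Weyl group of $\f k_2$. So the corresponding summand of $B\otimes N$ is a finite direct sum of produced modules, all with the same $z_0$-weight as $N_0$ and all in the good range. On such modules $\Gamma^s$ is faithful, by the Borel--Weil--Bott theorem. Hence the composite is zero. Thus the values at $1$ of the submodule $B\cdot N$ form a submodule of $\sigma_k$ that misses a $K_2$-type. They vanish, so $B\cdot N=0$, as claimed.

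The ideal $J$ kills every $\pi'_k$. Taking Taylor series, it kills every $\op{pro}_{\f p}\cR^s_{\f q}(\sigma_k)$. It therefore kills $\op{pro}_{\f p}$ of any module killed by $J_1$, and in particular it kills $\op{pro}_{\f q+\f n_1}(\sigma_k)$. Let $d$ be the dimension of the associated variety of $\op{Ann}\sigma$. The associated variety of an induced ideal is the closure of the induced orbit. So (K3) gives
\[
d+\dim\f g/\f g_2\le\dim\f g/\f l,\qquad\text{that is,}\qquad d\le\dim\f g_2/\f l .
\]
By \cite[Appendix]{BV}, the maximal ideal of $U(\f g_2)$ with the infinitesimal character of $\sigma$ has as its associated variety the closure of the Richardson orbit of $\f l$. This has dimension $\dim\f g_2/\f l$. A smaller primitive ideal has a strictly larger variety. Hence $\op{Ann}\sigma$ is maximal.

Consequently $\op{Ann}\sigma$ contains the annihilator of a generalized Verma module induced from a character of $\f l$. Tensoring that module with finite dimensional ones gives the following statement.
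\begin{equation}\label{eq:weak}
\parbox{0.85\textwidth}{If $F$ is finite dimensional, every infinitesimal character of $[\f g_2,\f g_2]$ occurring in $\sigma\otimes F$ has norm at least $|\rl|$.}
\end{equation}
Indeed, these characters are projections of $\rl+\gamma$ with $\gamma$ dominant for $\f l$. The same argument applies to every $\sigma$ in Definition \ref{def:arthur}. So $\sigma$ is weakly unipotent and in the fair range. By \cite{Vo84}, \cite[Ch.~XII]{KV}, $\cR^j_{\f q}(\sigma)=0$ for $j\ne s$, and $\pi(\lambda,\sigma)$ is unitary.

\subsection{Translating back}
Assume $z_0\ne0$, and put $I^j=\Ind_P^G\cR^j_{\f q}$. For a $G_2$-module $\sigma'$, call its infinitesimal character plus $\rho(\f u)$ its \emph{weight}. Each composition factor of $I^j(\sigma')\otimes F$ occurs in $I^j(\sigma'')$ for some composition factor $\sigma''$ of $\sigma'\otimes F$.

By \eqref{eq:far}, the irreducible module $\pi(\mu)$ is a quotient of $\pi'_k\otimes F_{k\rl}$. Also $\pi$ is a summand of $\pi(\mu)\otimes F_\mu^*$. So there are composition factors $\sigma'$ of $\sigma_k\otimes F_{k\rl}$ and $\sigma''$ of $\sigma'\otimes F_\mu^*$ such that $\pi$ occurs in $I^s(\sigma'')$, and whose weights satisfy
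\[
y'=\chi+kz_0+\gamma\in W(\chi+\mu),\qquad y''=y'-\gamma'\in W\chi .
\]
Here $\gamma$ is a weight of $F_{k\rl}$ and $\gamma'$ is a weight of $F_\mu$. We have $|\re y'|=(k+1)|\re\chi|$, so the triangle inequality forces $\re y'=(k+1)\re y''$. Therefore
\[
|\re y''-z_0|=\frac{|\rl+\gamma|}{k+1}\le|\rl|,\qquad |\re y''|^2=|z_0|^2+|\rl|^2 .
\]
Together these give $(\re y'',z_0)\ge|z_0|^2$, with equality only if $\gamma=k\rl$.

On the other hand, by \eqref{eq:weak} the component of $\re y''$ in the center of $\f g_2$ has norm at most $|z_0|$. So equality holds, and $\gamma=k\rl$ and $\gamma'=\mu$. Thus $\sigma'$ is the translate of $\sigma_k$ by $k\rl$, and $\sigma''$ is the translate of $\sigma'$ by $-k\rl-kz_0$. Both translations are equivalences, so $\sigma''=\sigma$. Hence $\pi$ is a composition factor of the unitary representation $\pi(\lambda,\sigma)$, and so is a summand of it.

\subsection{The momentum image}
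It remains to locate $\lambda_c=z_0$. We use the observation of \cite[\S3]{HW} that vector fields from the stabilizer of a point act at that point without differentiating. Let $X_i$ be an orthonormal basis of $\f g_\R$ for the Cartan inner product, and let $\xi\in i\f g_\R^*$. For $f\in\mathcal S$ and $x\in X$, restrict the functional $X\mapsto(Xf)(x)-\xi(X)f(x)$ to $\f g_x$, where the derivative term is multiplication by a conjugate of $\psi$. Estimating its norm and integrating over $X$ gives
\[
\sum_i\|(X_i-\xi(X_i))f\|^2\ge\op{dist}\bigl(\xi,\cM(H,\psi)\bigr)^2\,\|f\|^2 .
\]
This inequality passes to the representations $\pi'_k$.

By (U1), $\pi'_k$ contains a unit extremal vector of weight $k\lambda_c+O(1)$ in a lowest $K$-type. On it, the Casimir elements of $K$ and of $G$ both have eigenvalue $k^2|\lambda_c|^2+O(k)$. So for $\xi=k\lambda_c$ the left side of the inequality is $O(k)$. Hence $k\lambda_c$ is within $O(\sqrt k)$ of $\cM(H,\psi)$, and $\lambda_c$ lies in the asymptotic cone. This proves Theorem \ref{thm:standard}, and with it Theorem \ref{thm:main}. \qed

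\section{Examples and a Counterexample}\label{sec:ex}

\begin{example}
Let $G=\op{SL}(2,\R)$, and let $H$ be the identity component of the diagonal torus. Its center is split, so the second case of Section \ref{sec:unfold} applies. One use of Lemma \ref{lem:fourier}, along the upper triangular unipotent group $N$, gives
\[
L^2(G/H)\simeq\Ind_N^G\psi\oplus\Ind_N^G\bar\psi,\qquad\psi\ne1 .
\]
The two summands are standard. They are the representations that serve as counterexamples in \cite[\S8]{HW}. Thus twisted data arise even when we start from the trivial character.
\end{example}

\begin{example}
In \cite[Question 2]{HO}, Harris and Oshima ask whether $\op{supp}L^2(X)$ lies in the closure of the set of constituents of quantizations of orbits whose stabilizer is exactly a real form of $\f l_X$. We show that it need not, using discrete series that are well known \cite{Ko}.

Let $p\ge3$ and $n=2p-1$. Let $G=\op{U}(p,p-1)$ act on
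\[
X=\{(x,y)\in\C^p\times\C^{p-1}\mid |x|^2-|y|^2=1\}.
\]
Then $\f l_X=\f{gl}_1\times\f{gl}_1\times\f{gl}_{n-2}$. For an integer $a>p$, consider
\[
f=x_1^a\,|x|^{-2(a+p-1)} .
\]
This is the Kelvin transform of a harmonic polynomial. So it is killed by the indefinite Laplacian, and it is homogeneous of bidegree $(1-p,\,1-p-a)$. It is therefore an eigenfunction of $Z(\f g)$, with infinitesimal character
\[
\pm(0,\ a,\ p-2,\ p-3,\ \ldots,\ 2-p).
\]
On the locus $|x|=\cosh t$ it has size $O(e^{-(a+2p-2)t})$, while the volume density grows like $e^{(4p-4)t}$. Since $f$ is $K$-finite, it generates a finite sum of discrete series for $X$.

A representation in the set above has infinitesimal character $(\lambda_1,\lambda_2,c+\rho_{n-2})$. Either $\lambda_1,\lambda_2,c$ are distinct half integers, or $\lambda_2=\bar\lambda_1$. Both conditions persist under limits. The only string of $n-2$ consecutive integers in the infinitesimal character of $f$ is $\rho_{n-2}$ itself. This forces $c=0$ and $\{\lambda_1,\lambda_2\}=\{0,\pm a\}$, which satisfies neither condition.

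In Theorem \ref{thm:main} these discrete series have $\f g_2=\f{gl}_1\times\f{gl}_{n-1}$, which is strictly larger than $\f l_X$, and $\sigma$ is unipotent but not a character. So singular parameters cannot be omitted from Definition \ref{def:arthur}.
\end{example}

\end{document}
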